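\documentclass{amsproc}
\usepackage{amsmath,amssymb,enumerate}
\def\R{\mathbb{R}}
\def\ve{\varepsilon}
\def\cA{\mathcal{A}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-planar stable anisotropic minimal surfaces in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an even, real analytic, elliptic parametric integrand $F$ on $\R^3$ and a complete, two-sided, stable $F$-minimal immersed surface that is not a plane. Hence the stable Bernstein theorem fails for general elliptic functionals in dimension three. The same integrand admits complete stable surfaces of every constant anisotropic mean curvature.
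\end{abstract}

\maketitle

\section{Introduction.}

Let $F$ be an \emph{elliptic integrand} on $\R^3$, i.e., a positively $1$-homogeneous function, smooth and positive off the origin, with $D^2F(\nu)$ positive definite on $\nu^\perp$. A surface $\Sigma$ with unit normal $N$ has anisotropic area $\cA_F(\Sigma)=\int_\Sigma F(N)$.

\begin{definition}
Given $H\in\R$, an \emph{$(F,H)$-surface} is a two-sided immersed surface that is critical for $\cA_F-H\,{\rm Vol}$. It is \emph{$F$-minimal} if $H=0$. It is \emph{stable} if the second variation of this functional is non-negative for all compactly supported variations.
\end{definition}

The anisotropic stable Bernstein problem asks whether planes are the only complete stable $F$-minimal surfaces in $\R^3$. We show that they are not. Let $\mathcal V$ be the set of the $24$ points obtained by permuting the coordinates of $(\pm1,\pm1,\pm(\sqrt2-1))$. For even $p$, consider the elliptic integrand
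\[
F_p(\nu)=\Big(\sum_{v\in\mathcal V}(v\cdot\nu)^p\Big)^{1/p}+\frac{|\nu|}{p}.
\]

\begin{theorem}\label{main}
If $p$ is a sufficiently large even integer, then for every $H\in\R$ there is a complete, connected, stable $(F_p,H)$-surface immersed in $\R^3$ that is not a plane.
\end{theorem}

Taking large intrinsic balls in the example with $H=0$, we obtain:

\begin{corollary}
Stable $F_p$-minimal surfaces satisfy no curvature estimate of the form $|A|\le C/{\rm dist}_\Sigma(\cdot,\partial\Sigma)$.
\end{corollary}

To our knowledge, the earlier results on this problem are the following.
\begin{enumerate}
\item For the area functional, a complete stable surface is a plane. This is due to do Carmo and Peng, Fischer-Colbrie and Schoen, and Pogorelov \cite{dCP,FS,Po} when $H=0$; see \cite{LR} for general $H$.
\item For $H=0$, the same holds if $F$ is close to the area integrand, by Lin \cite{Lin}; see also Colding and Minicozzi \cite{CM}.
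\item For $H=0$ and general $F$, it holds for entire graphs (Jenkins \cite{Je}) and under quadratic area growth (White \cite{Wh}).
\item In $\R^4$ there are non-flat anisotropic minimizers \cite{Mo,MY}, while flatness holds near the area integrand \cite{CL}. Those examples come from singular minimizing cones, which do not exist in $\R^3$ by \cite{SSA}.
\end{enumerate}

Our starting point is an idea of Meeks, Mira and P\'erez \cite{MMP}. They slice a surface by families of planes, and use the Poincar\'e--Hopf theorem to turn local information on its Gauss map into a global count. We make such a count for polyhedral saddle surfaces, and use it in the opposite direction. Stability will require faces with many holes, and the count forbids this on a compact or periodic surface (Lemma~\ref{count}). It does not forbid it on a tree of compact pieces, where each piece passes its index defect to its many descendants. This is a ``Ponzi scheme'' in the sense of Block and Weinberger \cite{BW}. No theorem of \cite{MMP} is used in the proofs.

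We also borrow the crystalline point of view of Taylor \cite{Ta}. Our condition on faces is a version of that of Jenkins and Serrin \cite{JS}, and is related to the calibrable facets of \cite{BNP}.

Section~\ref{sec2} introduces saddle complexes and proves a minimizing property for them. Section~\ref{sec3} constructs the complex that we need. In Section~\ref{sec4} we replace it by a smooth surface and prove Theorem~\ref{detailed}, which implies Theorem~\ref{main}.

\section{Saddle complexes.}\label{sec2}

\subsection{The truncated cube.}
Put $\kappa=\sqrt2-1=\tan(\pi/8)$. The convex hull of $\mathcal V$ is
\[
W=\{x\in\R^3 : |x_i|\le1,\ |x_1|+|x_2|+|x_3|\le1+\sqrt2\}.
\]
Its facets are six regular octagons of inradius $1$ and eight equilateral triangles of inradius $\kappa/\sqrt3$. All its edges have length $2\kappa$. Let $G$ be its symmetry group, which contains $-I$, and let $F_0$ be its support function. Each $F_p$ is $G$-invariant, and $F_p\to F_0$ uniformly on $\mathbb S^2$. For a set $E$ of finite perimeter we write $\cA_F(E)$ for the $F$-area of its reduced boundary $\partial^*E$, and $\cA_0=\cA_{F_0}$.

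\subsection{Complexes and their neighborhoods.}
A corner of a polygon is \emph{convex} or \emph{reflex} according to whether its interior angle is smaller or larger than $\pi$.

\begin{definition}\label{defP}
A \emph{saddle complex} is a connected surface $P$ without boundary, glued isometrically along edges from compact planar polygons, possibly with holes. Each edge has a sign $\sigma=\pm1$, and the following conditions hold.
\begin{enumerate}
\item Each face is either a regular \emph{hexagon} or a \emph{main face}. A main face has two orthogonal axes, and each of its edges not shared with a hexagon is parallel to one of them.
\item Three distinct faces meet at each vertex. They are either three main faces with angles $\frac\pi2,\frac\pi2,\frac{3\pi}2$, or a hexagon and two main faces with angles $\frac\pi4,\frac{5\pi}4$.
\item Along the boundary of a face, $\sigma$ changes exactly at the convex corners.
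\item The faces belong to a compact family of polygons.
\end{enumerate}
\end{definition}

\begin{lemma}[Index count]\label{count}
If $P$ is compact and has $v$ vertices, then the Euler characteristics of its main faces add up to $v/4$. In particular, some main face has no holes.
\end{lemma}
\begin{proof}
A foliation of a face $f$ by parallel lines has no singularities. By the Poincar\'e--Hopf theorem, the total turning of $\partial f$ relative to it is $2\pi\chi(f)$. At either kind of vertex, the exterior angles of the main faces add up to $\pi/2$.
\end{proof}

We next place $P$ in a flat three-manifold. Let $n_1,n_2,n_3$ be, in any order, either the coordinate vectors or the outer unit normals of three facets of $W$ with a common vertex. The spherical triangle $n_1n_2n_3$ has angles $\beta_i$ all equal to $\frac\pi2$ in the first case, and equal to $\frac\pi4,\frac\pi4,\frac{2\pi}3$ in the second. Put $\ell_i(x)=n_i\cdot x$ and
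\begin{equation}\label{model}
T=\max\{\ell_1,\min\{\ell_2,\ell_3\}\}\quad\text{or}\quad T=\min\{\ell_1,\max\{\ell_2,\ell_3\}\}.
\end{equation}
The boundary of $\{T<0\}$ has three faces, with angles $\pi+\beta_1,\beta_2,\beta_3$. Give the sign $+1$ to its convex edges and $-1$ to its concave edges. These models realize all the vertices in Definition~\ref{defP}.

Glue thin neighborhoods of the faces according to these models. The result is a flat three-manifold $M$ that contains a uniform neighborhood of $P$, and in which each face $f$ has a unit normal $n_f$. A main face determines a copy of $W$ through its normal and its axes. A hexagon determines one through its normal and its signed edges. The models show that these copies agree. Thus $M$ has an atlas with transition maps in $G\ltimes\R^3$, and every $G$-invariant integrand is defined on $M$.

Let $h=(h_f)$ be a family of numbers indexed by the faces, with $|h|=\sup|h_f|$ small. Replacing $\ell_f$ by $\ell_f-h_f$ in the local models defines a $1$-Lipschitz function $T_h$ on $M$. Let
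\[
\Omega(h)=\{T_h<0\},\qquad P(h)=\partial\Omega(h),
\]
and let $f(h)$ be the face of $P(h)$ that corresponds to $f$. The set $\Omega(h)$ increases with $h$, and $\{T_h=t\}=P(h+t)$. Energies of sets that agree outside a compact set will be compared on that compact set.

Let $c_f$ and $r_f$ be the center and the inradius of the facet of $W$ with normal $n_f$. Let $\phi_f$ be the support function of that facet translated by $-c_f$. Then
\begin{equation}\label{lower}
F_0(\nu)\ge c_f\cdot\nu+\phi_f(\nu).
\end{equation}
An edge $e$ of $P$ corresponds to an edge of $W$, with midpoint $m_e$. For either face $f$ adjacent to $e$, with outer conormal $\mu$ along $e$,
\begin{equation}\label{mid}
m_e=c_f+\sigma r_f\mu .
\end{equation}
Define the \emph{force} on $f$ by
\[
b_f(h)=r_f\int_{\partial f(h)}\sigma\,ds .
\]
Apply the divergence theorem to the constant field $c_f$ in the slab swept by $f$ when $h_f$ varies. By \eqref{mid},
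\begin{equation}\label{first}
\frac{\partial}{\partial h_f}\cA_0(\Omega(h))=b_f(h).
\end{equation}

Let $e$ be shared by $f$ and $f'$, and let $\vartheta$ be the angle between $n_f$ and $n_{f'}$. In $f(h)$, the line containing $e$ is displaced by $u_e=(h_{f'}-h_f\cos\vartheta)/\sin\vartheta$ in the direction $\sigma\mu$. Moving a side outwards by $u$ at a corner of angle $\beta$ lengthens it by $u\cot\beta$, and lengthens the adjacent side by $u/\sin\beta$. So, if $\beta_e,\beta_e'\in(0,\pi)$ are the angles of $f$ at the ends of $e$, taken modulo $\pi$, then
\begin{equation}\label{force}
b_f(h)=b_f(0)-r_f\sum_{e\subset\partial f}\Big(\tan\frac{\beta_e}2+\tan\frac{\beta_e'}2\Big)u_e .
\end{equation}

\subsection{Taut faces.}

\begin{definition}
A face $f$ is \emph{taut} with constant $\lambda<1$ if there is a continuous function $\psi$ on the oriented boundary of its universal cover $\widetilde f$ such that:
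\begin{enumerate}
\item $d\psi=\sigma\,ds$, and each deck transformation adds a constant to $\psi$.
\item If $p$ is a local maximum and $q$ is a local minimum of $\psi$, then
\[
\psi(p)-\psi(q)\le\lambda\,{\rm dist}_{\widetilde f}(p,q),
\]
unless $p,q$ are consecutive convex corners of a boundary component.
\end{enumerate}
\end{definition}

Note that the local extrema of $\psi$ are the convex corners. For the rest of this section, assume that all faces are taut with the same $\lambda$, and that all their boundary components contain convex corners. Positive constants $c,C$ may depend on $P$ but not on the face.

\begin{lemma}\label{face}
There exist $\delta_0,c>0$ and round disks $D_f$ in the interior of the faces with the following property. If $|h|\le\delta_0$ and $U\subset f(h)$ is a set of finite perimeter with $|U\cap D_f|\le\frac23|D_f|$, then
\[
J_f(U):=\int_{\partial^*U\cap{\rm Int}f(h)}\phi_f(\nu)+r_f\int_{\partial f(h)}\sigma\,{\rm tr}(1_U)\ \ge\ c|U| .
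\]
\end{lemma}
\begin{proof}
Fix a small $\alpha>0$ with $\cos\alpha\ge\lambda$. On each edge, erect inside $f$ an isosceles triangle with base angles $\alpha$, which we call an \emph{ear}. Let $K$ be the polygon that remains, and choose $D_f\subset{\rm Int}K$, uniformly over the compact family of faces.

Extend $\psi$ to each ear as a function that is constant on perpendiculars to its base. Along $\partial\widetilde K$ it has slope $\pm\cos\alpha$ and the same extrema as before. The arc of $\partial\widetilde K$ between consecutive convex corners has only reflex corners. It is therefore a shortest path in the simply connected flat surface $\widetilde K$. Together with tautness, this gives
\begin{equation}\label{lip}
\psi(p)-\psi(q)\le\cos\alpha\ {\rm dist}_{\widetilde K}(p,q)
\end{equation}
for every local maximum $p$ and local minimum $q$. Now \eqref{lip} follows for all $p,q\in\partial\widetilde K$: slide $p$ uphill and $q$ downhill along the boundary and use the triangle inequality.

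The formula $\inf_q\{\psi(q)+\cos\alpha\,{\rm dist}_{\widetilde K}(\cdot,q)\}$ extends $\psi$ equivariantly to $\widetilde K$. Its rotated gradient descends to a divergence free field $\xi$ on $f$. We have $|\xi|\le\cos\alpha$ on $K$, and $\xi$ is the constant $\sigma\mu$ on each ear.

Construct ears and $K(h)$ in $f(h)$ with the same angle. Transplant $\psi$ to $K(h)$ by a piecewise affine $(1+C\delta_0)$-bi-Lipschitz map, and keep $\xi=\sigma\mu$ on the ears. The new field is divergence free, except for a jump of size at most $C\delta_0$ in its normal component along $\partial K(h)$. Hence
\[
J_f(U)\ge\int_{\partial^*U\cap{\rm Int}f(h)}\big(\phi_f(\nu)-r_f\,\xi\cdot\nu\big)-C\delta_0\,Y,
\]
where $Y$ is the integral over $\partial K(h)$ of the inner trace of $1_U$.

For small $\delta_0$ the integrand is at least $c$ in ${\rm Int}K(h)$. In a closed ear whose base has unit direction $\mathbf e$, it is at least $\kappa|\nu\cdot\mathbf e|$. Since $U$ misses a third of $D_f$, the Poincar\'e and trace inequalities bound $|U\cap K(h)|+Y$ by $C$ times the perimeter of $U$ in ${\rm Int}K(h)$. Integrating along lines parallel to $\mathbf e$ bounds the area of $U$ in an ear by $C(Y+\int|\nu\cdot\mathbf e|)$. The lemma follows for small $\delta_0$.
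\end{proof}

\begin{lemma}\label{barrier}
Let $|h|\le\delta\le\delta_0/3$. Let $V\subset\{0<T_h\le2\delta\}$ be a bounded set of finite perimeter. Suppose that, for every $f$ and almost every $t$, the slice $V\cap f(h+t)$ covers at most two thirds of $D_f$. Then
\[
\cA_0(\Omega(h)\cup V)\ge\cA_0(\Omega(h))+c|V|.
\]
The same holds for $\Omega(h)\setminus V$ if instead $V\subset\{-2\delta\le T_h<0\}$.
\end{lemma}
\begin{proof}
As $t$ varies, $f(h+t)$ sweeps a prism $R_f$, and the edges sweep the walls between these prisms. Estimate $F_0(\nu)$ on $\partial^*V$ from below by \eqref{lower} inside $R_f$, and by $m_e\cdot\nu$ on the wall swept by $e$. Now apply the divergence theorem to $c_f$ in $V\cap R_f$.

The terms on $P(h)$ cancel the area of the part of $P(h)$ covered by $V$, since $c_f\cdot n_f=F_0(n_f)$. On each side of a wall there remains the flux of $m_e-c_f$ through the trace of $V$. By \eqref{mid} and slicing,
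\[
\cA_0(\Omega(h)\cup V)-\cA_0(\Omega(h))\ge\sum_f\int J_f\big(V\cap f(h+t)\big)\,dt\ge c|V| .
\]
For the last assertion, reverse the normal and all the signs, and use that $F_0$ is even.
\end{proof}

\section{A saddle complex whose main faces have many holes.}\label{sec3}

The construction depends on two small numbers $a,\varphi_0>0$ and on a large integer $k$, chosen in this order. Put $n=\lfloor k^{3/2}\rfloor$.

\subsection{Seams and pieces.}
A \emph{seam with first length $s$} is a polygonal arc in the boundary of a planar region. It advances in a fixed direction and consists of:
\begin{itemize}
\item a straight edge of length $s$;
\item $k$ notches, separated by straight edges of length $17$;
\item a last straight edge of length $39-s$.
\end{itemize}
A \emph{notch} has three edges: it goes $2$ units perpendicularly into the region, $12$ units forward, and $3$ units back out. The straight edges have one sign, called the sign of the seam, and the edges of the notches have the other. Thus a seam advances $29k+22$ units and drifts $k$ units outwards. The primitive of $\sigma\,ds$ along it is bounded independently of $k$.

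We use three kinds of planar \emph{pieces}. Each is bounded by a base, two seams, and one or two \emph{mirror segments} perpendicular to the seams at their far ends.
\begin{enumerate}
\item A \emph{ribbon} has base $[0,12]\times\{0\}$. Its seams go upwards from $(0,0)$ and $(12,0)$, with first lengths $7$ and $22$.
\item An \emph{elbow} of size $d\in\{2,3\}$ has as base the polygonal arc with vertices $(0,d),(d,d),(d,0)$. Its seams leave $(d,0)$ to the right with first length $7$, and $(0,d)$ upwards with first length $22$.
\item A \emph{quadrant} has the origin as base. Its seams go to the right with first length $s\in\{7,12,17\}$, and upwards with first length $s+5$.
\end{enumerate}
In a ribbon or an elbow, both seams have the sign opposite to that of the base. In a quadrant the two seams have opposite signs. Elbows and quadrants have two mirror segments, which meet at a right angle.

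\subsection{Rings and cells.}
A \emph{ring} is obtained by gluing pieces, or their mirror images, cyclically along the straight edges of their seams. The notches are left open. Two facing notches form a closed curve with edge lengths $2,12,3,3,12,2$, which we call a \emph{slot}. The bases form a closed curve, the \emph{plug} of the ring.

A ring \emph{of type I} consists of an elbow of size $2$, a ribbon, an elbow of size $3$ and a ribbon. The first lengths alternate between $7$ and $22$. Its plug is a copy of a slot, of either sign.

A ring \emph{of type II} consists of four repetitions of three ribbons followed by three quadrants. In each repetition, the seams preceding these six pieces have first lengths $7,22,7,22,17,12$. Its plug matches the boundary of the cross
\[
([-18,18]\times[-6,6])\cup([-6,6]\times[-18,18]).
\]
There are three ribbons along each arm, and the four arms have alternating signs. We regard the cross as a hole in a plane, and make two modifications.

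First, at each inner corner of the cross there meet six right angles: the perforated plane, two ribbons and three quadrants. The six edges $e_0,\dots,e_5$ between them have alternating signs. We replace this vertex by a regular hexagon of side $a$. The corner between $e_i$ and $e_{i+1}$ becomes an edge of the hexagon, which makes angle $\frac\pi4$ with $e_i$ and $\frac{5\pi}4$ with $e_{i+1}$, and has the sign of $e_{i+1}$. The total turning at each corner is unchanged. We do this compatibly with the rotation of order four, so the hole is still a closed polygon. Since that rotation reverses signs, $\int\sigma\,ds=0$ around the hole. We change the last edges of the two outer seams of each arm by $O(a)$, so that the two seams of each ribbon end at the same height.

Second, given $|\varphi|\le\varphi_0$, we add $\varphi/2$ to the two parallel sides of one positive arm. Now $\int\sigma\,ds=\varphi$ around the hole. We call $\varphi$ the \emph{flux} of the hole and of the ring.

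The mirror segments of a ring form a closed curve with an even number of right angles, namely $2$ or $12$. Color its straight arcs alternately with two colors. Take four copies of the ring indexed by $\mathbb Z_2^2$, and glue along the arcs of color $i$ the copies that differ only in the $i$-th index. The result is a \emph{cell}. It has four plugs, and its slots come in groups of four. Apart from hexagons, its faces are doubled ribbons and quadrupled elbows or quadrants. These are its main faces.

Let $f$ be one of these main faces, let $\Gamma$ be its boundary, and put $B=\int_\Gamma\sigma\,ds$. Then $B$ is bounded independently of $k$, and $\Gamma$ has length $O(k)$. Because the seams drift outwards, $f$ contains a square of side $ck$ at distance at least $ck$ from $\Gamma$, with $c$ independent of $k$. In this square we cut $4n$ holes parallel to the axes, each of flux $\varphi=-B/(4n)$, at mutual distances at least $c'k^{1/4}$. For large $k$ we have $|\varphi|\le\varphi_0$.

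To each group of four slots we glue the four plugs of a new cell of type I. We divide the holes of each main face into $n$ groups of four, and to each group we glue the plugs of a new cell of type II with the same flux. These new cells are the \emph{children} of the given one.

Start with two cells of type I, the \emph{roots}, and glue the plugs of each to one group of slots of the other. Attach children to all remaining slots and holes, and continue indefinitely. Let $P$ be the resulting surface.

At an end of a slot, two convex corners meet the reflex corner of an elbow. At a right-angled reflex corner of a notch or a hole, the other two corners are convex. The remaining vertices belong to hexagons. Hence $P$ is a saddle complex. By construction, $b_f(0)=0$ for every face.

\subsection{Tautness.}

\begin{proposition}\label{taut}
If $a,\varphi_0$ are small and $k$ is large, then all faces of $P$ are taut with a common constant.
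\end{proposition}
\begin{proof}
For a hexagon we can take $\lambda=\frac12$. Let $f$ be a main face, with holes centered at points $z_i$. Consider the closed form
\[
\theta=-\frac{\varphi}{2\pi}\sum_i d\arg(z-z_i).
\]
It has the same period as $\sigma\,ds$ on each component of $\partial f$. Moreover $|\theta|=O(k^{-1/4})$ on $f$ and $|\theta|=O(1/k)$ on $\Gamma$. So $\sigma\,ds-\theta=d\psi_0$ on $\partial f$, where $|\psi_0|\le C_0$ and $C_0$ is independent of $a,\varphi_0,k$. On $\partial\widetilde f$, let $\psi$ be the sum of $\psi_0$ and a primitive of $\theta$ on $\widetilde f$.

Let $p$ be a local maximum and $q$ a local minimum of $\psi$, not consecutive, at distance $\ell$. If $\ell\ge4C_0$ and $k$ is large, then $\psi(p)-\psi(q)\le2C_0+\ell/4\le3\ell/4$.

Suppose $\ell<4C_0$. Then the shortest path from $q$ to $p$ is homotopic to an arc that winds around one hole, or to an arc of $\Gamma$ of bounded length. As the seams diverge, such an arc of $\Gamma$ lies in one doubled seam or near one base. For $a=\varphi_0=0$ there are only finitely many such configurations, independently of $k$. By continuity, it suffices to check that $\psi(p)-\psi(q)<\ell$ in each of them. We may replace $\psi$ by $\pm\psi+{\rm const}$.

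\smallskip
\emph{A hole.} Here $\psi(p)-\psi(q)=36$. The path goes around at least three arms, so it meets three consecutive coordinate half-axes at distance at least $18$ from the center. Thus $\ell\ge36\sqrt2$.

\smallskip
\emph{One doubled seam, including its endpoints.} The arc from $q$ to $p$ begins and ends with straight edges, or it begins and ends with notches. In the first case it contains a notch, and $\psi(p)-\psi(q)$ is less than its advance in the direction of the seam. In the second case $\psi(p)-\psi(q)\le17$, because straight edges between notches have length at least $17$. The advance is then at least $41$.

It remains to consider pairs on the two different seams of a piece. Below, $j\ge0$ is an integer.

\smallskip
\emph{A ribbon.} The extrema and their values are:
\[
\begin{array}{c|c|c}
\text{base corner}&\text{minima, }\psi=5&\text{maxima, }\psi=22\\ \hline
\psi(0,0)=12\ (\max)&(-j,\,7+29j)&(-1-j,\,19+29j)\\
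\psi(12,0)=0\ (\min)&(13+j,\,34+29j)&(12+j,\,22+29j)
\end{array}
\]
If $q=(12,0)$, then $\psi(p)-\psi(q)=22<\sqrt{13^2+19^2}\le\ell$. Otherwise $\psi(p)-\psi(q)\le17<\sqrt{12^2+14^2}\le\ell$.

\smallskip
\emph{An elbow.} Normalize $\psi(d,0)=d$ and $\psi(0,d)=-d$. The other extrema on the horizontal seam have values $d-7$ and $d+10$, and lie in $\{x\ge d+7,\ y\le0\}$. Those on the vertical seam have values $22-d$ and $5-d$, and lie in $\{x\le0,\ y\ge d+22\}$. If $p$ is on the vertical seam, then
\[
\psi(p)-\psi(q)=29-2d\le25<\sqrt{9^2+24^2}\le\ell .
\]
If $p$ is on the horizontal seam, then $\psi(p)-\psi(q)\le16$. In this case $\ell\ge21$, since the maxima other than $(d,0)$ have $x\ge d+19$.

\smallskip
\emph{A quadrant.} Let $\psi$ have the local minimum $0$ at the origin. The horizontal seam has maxima $s$, and minima $s-17$ lying in $\{x\ge s+12,\ y\le-1\}$. The vertical seam has maxima $s+5$ lying in $\{x\le0,\ y\ge s+5\}$, and minima $s-12$ lying in $\{y\ge s+17\}$. The inequalities required are $22<\sqrt{19^2+13^2}$ and $12<24$.
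\end{proof}

\subsection{The force produced by a hole.}
Consider a hexagon $o$ and its neighbors $f_0,\dots,f_5$. Formula \eqref{force} with $\cos\vartheta=1/\sqrt3$ gives
\begin{equation}\label{hex}
b_o(h)=\sqrt6\,\kappa\Big(2\sqrt3\,h_o-\sum_{i=0}^5h_{f_i}\Big).
\end{equation}
Now consider a hole of a main face $g$, and its terms in \eqref{force}. A ribbon $f$ contributes $-2h_f$ if it is at the end of an arm, and $-\sqrt2\,h_f$ if it is at a side. A hexagon $o$, with $f_0=g$, contributes
\[
-\sqrt2\,\kappa(\sqrt3\,h_o-h_g)=\frac{\kappa}{\sqrt2}\Big(h_g-\sum_{i=1}^5h_{f_i}\Big)-\frac{b_o(h)}{2\sqrt3}.
\]
Put $\gamma=2\sqrt2\,\kappa=4-2\sqrt2$, so $1<\gamma<1.2$. For the whole hole, the coefficient of $h_g$ is $\gamma$. The coefficients of the main faces of the child are negative, with sum $-(8+8\sqrt2+5\gamma)=-(24+\gamma)$.

Let $Z_1,\dots,Z_n$ be the children attached to the holes of $g$. The outer boundary of $g$ has $O(k)$ edges, so
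\begin{equation}\label{balance}
\Big|\,b_g(h)-4\gamma n\,h_g+4(24+\gamma)\sum_{i=1}^n\bar h_i\,\Big|\le C_1\Big(k|h|+n\max_o|b_o(h)|\Big).
\end{equation}
Here $\bar h_i$ is a fixed convex combination of the values of $h$ on the main faces of $Z_i$. The maximum is over the hexagons of the $Z_i$, and $C_1\ge1$ is an absolute constant. We now fix $k$ so large that, in addition,
\begin{equation}\label{large}
n\ge25000\,C_1k .
\end{equation}

\section{Smooth stable surfaces near the complex.}\label{sec4}

In this section $F$ is a $G$-invariant elliptic integrand and $H$ is a number, with
\begin{equation}\label{close}
|F-F_0|\le\ve\ \text{ on }\mathbb S^2,\qquad |H|\le\ve .
\end{equation}
We will minimize $\mathcal F(E)=\cA_F(E)-H|E|$ between polyhedral obstacles. The difficulty is to keep the minimizer away from them over arbitrarily many generations of cells, with $\ve$ fixed.

Let $\delta\le\delta_0/3$ be small. A \emph{box} $I$ assigns to each face an interval $I_f=[h_f^-,h_f^+]\subset[-\delta,\delta]$. We require that $I_f\subset[-\delta/2,\delta/2]$ for main faces, and that all but finitely many of the intervals be points.

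The functional $\mathcal F$ attains its minimum among the sets with $\Omega(h^-)\subset E\subset\Omega(h^+)$. Both $\mathcal F$ and $\cA_0$ are submodular:
\[
\mathcal F(E\cap E')+\mathcal F(E\cup E')\le\mathcal F(E)+\mathcal F(E').
\]
Hence there is a largest minimizer $E(I)$, and it is non-decreasing in $h^-$ and $h^+$.

Let $\rho_f(t)$ be the proportion of the disk $D_f+tn_f$ that lies in $E(I)$. Define
\[
h_f(I)=\operatorname{ess\,sup}\{t:\rho_f(t)>2/3\}\in I_f .
\]
These numbers are also non-decreasing in $h^-$ and $h^+$.

\begin{lemma}\label{approx}
Fix $\delta$ sufficiently small. For every $\eta\in(0,\delta)$ there is $\ve>0$ such that, under \eqref{close}, the following hold for every box $I$, with $E=E(I)$ and $h=h(I)$.
\begin{enumerate}[(1)]
\item $\Omega(h-\eta)\subset E\subset\Omega(h+\eta)$.
\item If $h_f\ge h_f^-+\eta$, then $b_f(h)\le\eta$. If $h_f\le h_f^+-\eta$, then $b_f(h)\ge-\eta$.
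\end{enumerate}
\end{lemma}
\begin{proof}
Comparison with $\Omega(h^-)$ gives uniform local bounds for the perimeter of $E$. Therefore
\begin{equation}\label{almost}
\cA_0(E)\le\cA_0(E')+C\ve
\end{equation}
for every competitor $E'$ that differs from $E$ only near one face and its neighbors.

By definition, $\rho_f\le\frac23$ almost everywhere above $h_f$. We claim that $\rho_f\ge\frac13$ almost everywhere below $h_f$. Otherwise there are generic heights $t<t'$ with $\rho_f(t)<\frac13$ and $\rho_f(t')>\frac23$. Then at least a third of the normal segments through $D_f$ cross $\partial^*E$ three times or more. Since $F_0(\nu)\ge F_0(n_f)|\nu\cdot n_f|$, the $F_0$-area of $\partial^*E$ over $D_f$ is at least $\frac53F_0(n_f)|D_f|$. But comparison with $\Omega(h^-)$ over $D_f$ bounds this area by $F_0(n_f)|D_f|+C(\delta+\ve)$. This proves the claim for small $\delta,\ve$. From now on $\delta$ is fixed, and constants may depend on it.

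Fix a face $f$. Let $h'$ equal $h$ on $f$ and its neighbors, and equal $\delta$ elsewhere. Lemma~\ref{barrier} applies to $h'$ and $V=E\setminus\Omega(h')$. By submodularity,
\[
\cA_0(E\cap\Omega(h'))\le\cA_0(E)-c|V|,
\]
so $|V|\le C\ve$ by \eqref{almost}. The claim lets us argue in the same way on the other side. Thus
\begin{equation}\label{vol}
|E\,\triangle\,\Omega(h)|\le C\ve\quad\text{in a fixed neighborhood of each face.}
\end{equation}

Suppose that $T_h(x)>\eta$ and that $E$ has positive measure in every ball centered at $x$. Removing from $E$ such a ball of radius $r<\eta$ is admissible. With the isoperimetric inequality, this gives $v^{2/3}\le Cv'$ for $v(r)=|E\cap B(x,r)|$. So $v(\eta)\ge c\eta^3$, which contradicts \eqref{vol} for small $\ve$. The complement of $E$ is treated likewise, and (1) follows.

For (2), suppose $h_f\ge h_f^-+\eta$. Let $h''$ be obtained from $h$ by lowering $h_f$ by $u=\sqrt\ve\le\eta$. By \eqref{vol} and the coarea formula, there is a neighborhood $O$ of $f$ such that $\partial O$ meets $E\triangle\Omega(h)$ in area at most $C\ve$. We may take $O$ to contain the closure of $\Omega(h)\triangle\Omega(h'')$.

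Let $E_1$ agree with $E$ in $O$ and with $\Omega(h)$ outside. Let $E_2$ agree with $\Omega(h'')$ in $O$ and with $E$ outside. Then
\[
\cA_0(E_1)+\cA_0(E_2)\le\cA_0(E)+\cA_0(\Omega(h''))+C\ve .
\]
Lemma~\ref{barrier} applies to both $E_1\cup\Omega(h)$ and $E_1\cap\Omega(h)$, so submodularity gives $\cA_0(E_1)\ge\cA_0(\Omega(h))$. Also, \eqref{almost} applies to $E_2$. By \eqref{first},
\[
-C\ve\le\cA_0(\Omega(h''))-\cA_0(\Omega(h))\le-u\,b_f(h)+Cu^2 .
\]
Hence $b_f(h)\le C\sqrt\ve$. The other inequality is symmetric.
\end{proof}

Put
\[
w=\frac{\delta}{2500},\qquad\eta=\frac{w}{20\,C_1},
\]
and fix the corresponding $\ve$. Say that a face $f$ is \emph{loose} for a box $I$ if $h_f(I)$ is at distance at least $w/4$ from both ends of $I_f$. For a cell $Z$, let $\mathcal T(Z)$ consist of $Z$ and its descendants, with $Z$ as first generation. Neither root counts as a descendant of the other.

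By \eqref{balance}, an error in the position of the children is amplified in the parent. The next lemma compensates for this by preparing each child in two positions and mixing them.

\begin{lemma}\label{induct}
Assume \eqref{close}. Given $m\ge0$, a cell $Z$ and a sign $\pm$, one can choose intervals for the faces of $\mathcal T(Z)$, as allowed in a box, so that:
\begin{enumerate}[(1)]
\item The intervals of the main faces of $Z$ lie in $\pm[\delta/10,\delta/2]$ and have length at most $w$. Those of its hexagons equal $[-\delta,\delta]$.
\item For every box that extends this choice, all faces in the first $m$ generations of $\mathcal T(Z)$ are loose.
\end{enumerate}
\end{lemma}
\begin{proof}
First consider any box and a hexagon $o$ with $I_o=[-\delta,\delta]$. If $h_o>0.9\,\delta$, then \eqref{hex} gives $b_o>\delta/10$, which contradicts Lemma~\ref{approx}. The case $h_o<-0.9\,\delta$ is similar. So $o$ is loose, and
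\begin{equation}\label{hexsmall}
|b_o|\le\eta .
\end{equation}

We argue by induction on $m$. For $m=0$, use the point $\pm\delta/2$ for the main faces of $Z$, and the point $0$ for all faces of its descendants. Assume the lemma for $m$. On the subtrees of the children of $Z$ of type I, use the choice with sign $+$.

Fix a main face $g$ of $Z$, and let $Z_1,\dots,Z_n$ be the children attached to its holes. The only face outside $\mathcal T(Z_i)$ adjacent to $\mathcal T(Z_i)$ is $g$. If $I_g=\{s\}$, then the part of $\Omega(h^+)\setminus\Omega(h^-)$ along $\mathcal T(Z_i)$ is at positive distance from the rest. In that case the minimizer there depends only on $s$ and on the intervals of $\mathcal T(Z_i)$.

Let $y_i^+(s)$ and $y_i^-(s)$ be the resulting values of $\bar h_i$, for the two choices on $\mathcal T(Z_i)$ given by the induction hypothesis. These functions are non-decreasing. By (1), $y_i^\pm$ takes values in a subinterval of $\pm[\delta/10,\delta/2]$ of length $w$.

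Divide $\pm[\delta/10,\delta/2]$, with the sign prescribed for $Z$, into $1000$ intervals of length $w$. On one of them, $\sum_i(y_i^++y_i^-)$ increases by at most $2nw/1000$. Take this interval as $I_g$, and let $x$ be its midpoint.

Now switch signs $\tau_1,\dots,\tau_n$ from $-$ to $+$, one at a time. The sum $\sum_iy_i^{\tau_i}(x)$ passes from at most $-n\delta/10$ to at least $n\delta/10$, in steps of size at most $\delta$. Since $100<4(24+\gamma)<101$ and $|4\gamma nx|<3n\delta$, some choice of signs satisfies
\begin{equation}\label{mix}
\Big|4(24+\gamma)\sum_iy_i^{\tau_i}(x)-4\gamma nx\Big|\le101\,\delta .
\end{equation}
Use the choice with sign $\tau_i$ on $\mathcal T(Z_i)$. Do this for every main face $g$ of $Z$, and give the hexagons of $Z$ the interval $[-\delta,\delta]$.

Let $I$ be a box that extends these choices, and put $h=h(I)$. By the induction hypothesis and the first paragraph, we only need to show that each main face $g$ of $Z$ is loose. By monotonicity, $\bar h_i$ lies between the values of $y_i^{\tau_i}$ at the two ends of $I_g$. Therefore \eqref{balance}, \eqref{large}, \eqref{hexsmall} and \eqref{mix} give
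\[
|b_g(h)-4\gamma n(h_g-x)|\le\frac{202\,nw}{1000}+101\,\delta+C_1k\delta+C_1n\eta\le\frac{nw}2 .
\]
If $h_g\ge x+w/4$, then $b_g(h)\ge nw/2>\eta$, which contradicts Lemma~\ref{approx}. In the same way $h_g>x-w/4$. So $g$ is loose.
\end{proof}

\begin{theorem}\label{detailed}
There is $\ve>0$ such that, for every $G$-invariant elliptic integrand $F$ and every $H$ that satisfy \eqref{close}:
\begin{enumerate}[(1)]
\item The flat manifold $M$ contains a smooth, complete, properly embedded surface $\partial E$ that is not totally geodesic. The set $E$ minimizes $\mathcal F$ under compact perturbations in a neighborhood of $\partial E$.
\item There is a complete, simply connected, stable $(F,H)$-surface immersed in $\R^3$ that is not a plane.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Lemma~\ref{induct} to both roots. We get boxes $I^m$ for which all faces of the first $m$ generations are loose. After passing to a subsequence, $h(I^m)\to h$ on each face and $E(I^m)\to E$ in $L^1_{\rm loc}$.

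Let $O=\{|T_h|<3\eta\}$, and recall that $w/4\ge5\eta$. Every compact subset of $O$ lies between the obstacles of $I^m$ for large $m$. By the compactness theorem for minimizers (see \cite{DM}), $E$ minimizes $\mathcal F$ in $O$. Lemma~\ref{approx} gives
\[
\Omega(h-\eta)\subset E\subset\Omega(h+\eta).
\]

We now use the regularity theorem of Almgren, Schoen and Simon \cite{SSA}: in dimension three, the boundary of a local minimizer of a smooth elliptic parametric integral is a smooth embedded surface. It remains true with the volume term. Indeed, that term disappears under blow-up, and the small-excess regularity theorem holds for almost minimizers \cite{SS,DM}. So $\partial E$ is smooth. It is closed in the complete set $\{|T_h|\le\eta\}$, and hence it is complete.

Take a long edge shared by two main faces, and a point $x\in\partial E$ within $C\delta$ of its midpoint. Let $\Sigma$ be the component of $\partial E$ through $x$. If $\Sigma$ were totally geodesic, it would contain a flat disk centered at $x$ of radius independent of $\delta$. This disk would lie within $C\delta$ of two half-planes that meet at a right angle along the edge. That is impossible if $\delta$ was chosen small, and (1) is proved.

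The surface $\Sigma$ is a stable $(F,H)$-surface in $M$. A developing map of $M$ immerses its universal cover $\widetilde\Sigma$ isometrically in $\R^3$. Since the transition maps preserve $F$, this immersion is a complete non-planar $(F,H)$-surface.

Finally, the Jacobi operator $L$ is a self-adjoint elliptic operator of second order. So stability is equivalent to the existence of a function $v>0$ with $Lv\le0$, as in \cite{FS}. Such a function lifts from $\Sigma$ to $\widetilde\Sigma$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For large even $p$, Theorem~\ref{detailed} applies to $F_p$ and all $|H|\le\ve$. Homotheties of $\R^3$ give the remaining values of $H$.
\end{proof}

\begin{remark}
Two features of the construction produce the positive term $4\gamma n\,h_g$ that dominates \eqref{balance}. The constant $\gamma$ comes entirely from the hexagons, which is why we truncate the cube. The factor $n$ requires holes in every main face, and by Lemma~\ref{count} this rules out a compact quotient of $P$.
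\end{remark}

\begin{remark}
The surfaces in Theorem~\ref{main} are immersed, and we do not claim that they are embedded in $\R^3$. The proof gives no useful value of $p$. In view of \cite{Lin}, it would be interesting to know how far an integrand can be from the area while the stable Bernstein theorem remains valid.
\end{remark}

\end{document}
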